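\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\G}{\mathbb G}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Cl}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\epsilon}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Var}{Var}

\title{Percolation on finite transitive graphs:\\
the triangle condition and the giant component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Borgs, Chayes, van der Hofstad, Slade and Spencer derived the percolation
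triangle condition on a torus from a triangle condition for random walk. We
prove this implication for every finite connected transitive graph. We also
prove a converse: the percolation triangle and the triangle of a suitably
killed walk are comparable as soon as either is small. Matrix inequalities
replace the Fourier transform in the analysis of the lace expansion.

We then study $p=p_c+\eps/\Omega$, where $\Omega$ is the degree, $V$ the volume
and $V^{-1/3}\ll\eps\ll1$. The triangle condition alone forces a cluster of
order $\eps V$, which answers a question of the same authors. Under the random
walk condition this cluster is unique and its size is concentrated. The size is
$(2+o(1))\eps V$ if the random walk triangle tends to zero. Examples include
tori of large fixed dimension, transitive expanders of large degree and
arbitrary girth, and the permutahedron.
\end{abstract}

\section{Introduction and results}

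\subsection{Introduction}

In \cite{I,II}, Borgs, Chayes, van der Hofstad, Slade and Spencer gave a
two-step method for comparing percolation on a finite graph with the
Erd\H{o}s--R\'enyi random graph. The first step \cite{I} describes the
subcritical phase and the scaling window on any transitive graph that obeys a
triangle condition. The second step \cite{II} deduces that condition from an
estimate on random walk.

The method has two gaps. The second step uses Fourier analysis and is confined
to tori. The first step gives no lower bound of the right order on the largest
cluster above the window. This paper fills both gaps, assuming only
transitivity and the random walk estimate of \cite{II}.

\subsection{Two triangle diagrams}

Throughout, $\G$ is a finite connected transitive graph with vertex set $\V$,
volume $V=|\V|$, degree $\Omega$ and a fixed origin $0$. Bonds are occupied
independently with probability $p$. Let $\Cl(x)$ be the cluster of $x$, let
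$\Cl=\Cl(0)$, and let $\Cl_1,\Cl_2$ be the largest and second largest clusters.
We regard $\tau_p(x,y)=\P_p(x\conn y)$ as a matrix. The susceptibility is
$\chi(p)=\E_p|\Cl|$, and the triangle diagram is the matrix $\nabla_p=\tau_p^3$.
Following \cite{I}, we fix a small $\lambda>0$ and define $p_c$ by
$\chi(p_c)=\lambda V^{1/3}$. Put
\[
a(p)=\frac1\Omega+\max_{x,y}\big(\nabla_p(x,y)-\delta_{x,y}\big).
\]
The \emph{triangle condition} says that $a(p_c)$ is below a small absolute
constant. The term $1/\Omega$ is only a convenience, since
$\nabla_p(x,y)\ge p\ge(1-1/\chi(p))/\Omega$ for neighbours $x,y$.

Let $D$ be the transition matrix of simple random walk, with eigenvalues
$1=\nu_1>\nu_2\ge\dots\ge\nu_V$. For $\ell\ge1$, the matrix
$G_\ell=(I-(1-1/\ell)D)^{-1}$ is the Green function of the walk with mean
lifetime $\ell$. Define
\[
b(p)=\frac1V\sum_{i\ge1}\frac{\nu_i^2}{[1-(1-1/\chi(p))\nu_i]^3},
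\qquad
\beta=\frac1\Omega+\frac1V\sum_{i\ge2}\frac{\nu_i^2}{(1-\nu_i)^3}.
\]
On a torus the $\nu_i$ are the values of $\hat D$, and $\beta$ is, within a
factor $2$, the best constant in \cite[Assumption~1.1]{II}. Since
$b(p)=(D^2G_{\chi(p)}^3)(0,0)$, the function $b$ is increasing. Negative
eigenvalues contribute at most $D^2(0,0)=1/\Omega$ to it, so
\begin{equation}\label{bbeta}
1/\Omega\le b(p)\le\beta+\chi(p)^3/V.
\end{equation}
We write $A\le B$ for the entrywise order on matrices and $A\preceq B$ for the
order of quadratic forms.

\subsection{Main results}

\begin{theorem}[The triangle condition]\label{thm:tri}
There are absolute constants $c_0,C>0$ such that, for every finite connected
transitive graph and every $p$ with $\min\{a(p),b(p)\}\le c_0$,
\begin{gather}
C^{-1}b(p)\le a(p)\le C\,b(p),\label{equiv}\\
\big(1-Ca(p)^{1/3}\big)G_{\chi(p)}\preceq\tau_p\preceq
\big(1+Ca(p)^{1/3}\big)G_{\chi(p)},\label{ir}\\
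\nabla_p(x,y)\le\delta_{x,y}+C\beta+10\,\chi(p)^3/V.\label{strong}
\end{gather}
In particular, these bounds hold for all $p\le p_c$ if $\beta+\lambda^3\le c_0$.
\end{theorem}

For tori, \eqref{strong} is the main theorem of \cite{II}, where $C=13$. The
results of \cite{I} on the subcritical phase and the window now apply to every
transitive graph with small $\beta$. By \eqref{equiv}, the triangle condition
at a given susceptibility is, up to constants, a property of the spectrum of
$D$.

The next two theorems concern a sequence of graphs with $V\to\infty$, with
$\lambda$ fixed, and with
\begin{equation}\label{regime}
p=p_c+\eps/\Omega,\qquad \eps\to0,\qquad \eps^3V\to\infty .
\end{equation}
An event holds a.a.s.\ if its probability tends to $1$.

\begin{theorem}[Existence of a giant]\label{thm:exist}
There is an absolute $a_0>0$ such that, if $a(p_c)\le a_0$ and \eqref{regime}
holds, then $|\Cl_1|\ge c\,\eps V$ a.a.s., where $c=c(\lambda)>0$.
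\end{theorem}

With the upper bounds of \cite[Theorem~1.4]{I}, this gives
$\E_p|\Cl_1|=\Theta(\eps V)$ and $\chi(p)=\Theta(\eps^2V)$. It is asked after
that theorem whether the largest cluster can be $o(\eps V)$ under the triangle
condition. The answer is no.

\begin{theorem}[Uniqueness and size of the giant]\label{thm:giant}
There are absolute $\beta_0,\lambda_0>0$ with the following property. Assume
$\beta\le\beta_0$, $\lambda\le\lambda_0$ and \eqref{regime}, and let
$\theta=\E_p|\Cl_1|/V$.

\smallskip\noindent
{\rm i)} We have $\theta=\Theta(\eps)$ and $\chi(p)=(1+o(1))\theta^2V$, and
\[
\frac{|\Cl_1|}{\theta V}\to1,\qquad\frac{|\Cl_2|}{\eps V}\to0
\qquad\text{in probability.}
\]
{\rm ii)} If $\beta\to0$, then $\theta=(2+o(1))\eps$.
\end{theorem}

By \cite[Proposition~1.2]{II}, part i) applies to the nearest-neighbour torus
$\mathbb Z_r^n$ with $n$ large and fixed, and to sufficiently spread-out tori
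with $n>6$. Both parts apply to all Hamming graphs. Here are further examples.

\begin{prop}[Examples]\label{prop:ex}
We have $\beta=O(1/\Omega)$ for transitive graphs with $1-\nu_2$ bounded away
from zero, for the Cartesian powers $H^n$ of a fixed connected transitive graph
$H$, and for the permutahedron (the Cayley graph of $S_n$ generated by adjacent
transpositions).
\end{prop}

\subsection{Discussion}

\subsubsection{Earlier work}

The closest result is that of van der Hofstad and Nachmias \cite{HN}. They
proved the conclusions of Theorem~\ref{thm:giant}, with the constant $2$, for
the hypercube, settling a conjecture of \cite{III}. They also obtained the
triangle condition and, for $\eps=o(1/t)$, the same conclusions on a class of
transitive graphs. Here $t$ is the uniform mixing time of non-backtracking
walk. Their class is defined by three conditions: $\Omega\to\infty$,
$[p_c(\Omega-1)]^t\to1$, and a non-backtracking triangle of size $o(1/\log V)$.
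They name tori of fixed dimension and bounded degree expanders of low girth as
the main cases beyond their method. Earlier, Nachmias \cite{Na} gave random
walk criteria for graphs whose window contains $1/(\Omega-1)$.

On high-dimensional tori, the window itself is now understood in detail
\cite{BN}. For giants of positive density, see \cite{EH} for general transitive
graphs and \cite{CDE} for the permutahedron. On the infinite lattice,
alternatives to the lace expansion are developed in \cite{DP,DMPS}, and a
renormalisation of the slightly supercritical phase in \cite{GHL}. These last
works use Euclidean geometry.

\subsubsection{The hypotheses}

Theorem~\ref{thm:giant} fails under the triangle condition alone. For the
Cartesian product $K_n\times K_2$ we have $b(p)\le2\chi(p)^3/V+O(1/n)$, so the
triangle condition holds. Under \eqref{regime}, each copy of $K_n$ contains a
giant, and a.a.s.\ no occupied bond between the copies touches either giant.

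As in \cite{II}, our results require a small parameter, so they do not reach
the nearest-neighbour torus in dimension $7$. On tori, \cite[Theorem~6.1]{II}
has a better error term than \eqref{ir}. We do not determine the order of
$|\Cl_2|$.

\subsubsection{The method}

We use the expansion of Hara and Slade \cite{HS} and a continuity argument, as
in \cite{II}. Two tools replace the Fourier transform. A H\"older inequality in
Schatten norms bounds each diagram as a whole; the combinatorial input is a
variant of Jaeger's lemma on three spanning trees \cite{Ja}. A double
commutator estimate replaces the second differences of $\hat\tau_p$. Operator
methods for diagrams on transitive graphs were used before in \cite{Hu}.

Above the window we follow one cluster as $p$ increases, which is a form of
sprinkling \cite{AKS}, and we track its capacity as well as its volume. The
basic inequality \eqref{exit} is in the spirit of \cite{DT}. Bounding hitting
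probabilities by capacities through a second moment is classical; see
\cite{ASS} for percolation on $\mathbb Z^n$. The constant $2$ comes from a
change of measure along an exploration, a device used in \cite{DM,Hu}.

\subsection{Organization}

Section~\ref{sec:ex} treats the examples. Sections~\ref{sec:diag}
and~\ref{sec:boot} prove Theorem~\ref{thm:tri}. Sections~\ref{sec:exist}
and~\ref{sec:unique} prove Theorems~\ref{thm:exist} and~\ref{thm:giant}.
Positive constants $c,C$ may change from line to line.

\section{Proof of Proposition~\ref{prop:ex}}\label{sec:ex}

Separating the eigenvalues at $1/2$ gives, for each integer $j\ge1$,
\[
\beta\le9/\Omega+4^j(1-\nu_2)^{-3}D^{2j}(0,0).
\]
For expanders take $j=1$. In the other two examples $\Omega=\Theta(n)$, and a
closed walk cannot use a coordinate, respectively a generator, exactly once.
A closed walk of length $2j$ therefore uses at most $j$ of them, and
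$D^{2j}(0,0)\le C_jn^{-j}$. For $H^n$ we have $1-\nu_2\ge c/n$, and we take
$j=4$. For the permutahedron, the standard bound
$1-\nu_2\ge1/(2\Omega\,\mathrm{diam}^2)$ for Cayley graphs gives
$1-\nu_2\ge n^{-5}$, and we take $j=16$. \qed

\section{Diagrammatic estimates}\label{sec:diag}

\subsection{Invariant matrices}

In this section and the next, all constants are absolute. For a matrix indexed
by $\V$, let $\tr A=V^{-1}\sum_xA(x,x)$ and
$\|A\|_r=(\tr(A^*A)^{r/2})^{1/r}$, with $\|A\|_\infty$ the operator norm.
These norms increase with $r$ and satisfy H\"older's inequality. The entrywise
product is written $A\circ B$.

Let $\Gamma$ be the automorphism group of $\G$, and let $\mathcal A$ be the
$*$-algebra of complex matrices with $A(\gamma x,\gamma y)=A(x,y)$ for all
$\gamma\in\Gamma$. For $A\in\mathcal A$ and $f:\V\to\mathbb R$, put
\[
S(A)=\sum_x|A(0,x)|,\qquad
\En_A(f)=\frac12\sum_{x,y}|A(x,y)|\,(f(x)-f(y))^2 .
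\]
A \emph{weight} is a matrix
$\psi(x,y)=|\Gamma|^{-1}\sum_{\gamma}(f(\gamma x)-f(\gamma y))^2$ with $f$ real.
Weights take the place of $1-\cos(k\cdot x)$. They lie in $\mathcal A$, and
\begin{equation}\label{weight}
S_\psi(A):=S(\psi\circ A)=2V^{-1}\En_A(f).
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{split}
\psi(x_0,x_n)\le n\sum_{i=1}^n\psi(x_{i-1},x_i),
\qquad\text{and so}\qquad S_\psi(A^n)\le n^2S(A)^{n-1}S_\psi(A).
\end{equation}

Write $\tau=\tau_p$, $J=p\Omega D$, $\tilde\tau=J\tau$ and $\eta=a(p)^{1/3}$.
We have $\ip f{\tau f}=\E_p\sum_K(\sum_{x\in K}f(x))^2$, where $K$ runs over the
clusters. Isolated vertices show that $\tau\succeq(1-p)^\Omega I$. Since
$\tr\tau=1$,
\begin{equation}\label{t3}
\|\tau-I\|_3^3\le\tr[(\tau-I)^2(\tau+2I)]=\nabla_p(0,0)-1\le\eta^3 .
\end{equation}
Also $\|D\|_3^3\le\tr D^2=1/\Omega\le\eta^3$. Thus, if $\eta\le1$ and
$p\Omega\le2$,
\begin{equation}\label{norms}
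\|\tau\|_3\le2,\qquad\|\tilde\tau\|_3\le4\eta .
\end{equation}

\subsection{The lace expansion}

We quote the following from \cite[Sections~3.2 and 4.1]{II}, where it is
established for arbitrary finite graphs. There are entrywise nonnegative
matrices $\Pi^{(N)}$, invariant under automorphisms, such that for $n\ge1$
\begin{equation}\label{lace}
\tau=\Big(I+\sum_{N=0}^n(-1)^N\Pi^{(N)}\Big)(I+J\tau)+R_n,
\qquad|R_n(x,y)|\le(\Pi^{(n)}J\tau)(x,y).
\end{equation}
The matrix $\Pi^{(0)}$ is the probability of a double connection between
distinct vertices. The BK inequality gives $\tau\le I+\tilde\tau$ and
$\Pi^{(0)}\le\tau\circ\tilde\tau$. For $N\ge1$,
\begin{equation}\label{diag}
\Pi^{(N)}(x,y)\le\sum_{\vec s,\vec t,\vec u,\vec v}
T(x,s_1,t_1)\,T(u_N,v_N,y)\prod_{i=1}^N\tau(s_i,u_i)\tilde\tau(t_i,v_i)
\prod_{i=1}^{N-1}B(u_i,v_i,s_{i+1},t_{i+1}),
\end{equation}
where $T(s,u,v)=\tau(s,u)\tau(u,v)\tau(v,s)$ and
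\[
B(u,v,s,t)=\tau(u,v)\tau(v,s)\tau(s,t)\tau(t,u)
+\delta_{v,s}\sum_w\tau(v,w)T(w,u,t).
\]
The right side of \eqref{diag} is a sum of $2^{N-1}$ diagrams. Each is a chain
of $N+1$ blocks, and consecutive blocks are joined by one $\tau$-line and one
$\tilde\tau$-line. The end blocks are triangles. Every other block is a square,
or a triangle with a pendant line $vw$. In all there are $5N+2$ lines $\tau$ and
$N$ lines $\tilde\tau$.

\subsection{A H\"older inequality for diagrams}

Let $F$ be a connected loopless multigraph whose lines $e=(e^-,e^+)$ carry
matrices $A_e\in\mathcal A$. Its \emph{value} is
$F(A)=V^{-1}\sum_{\mathbf x}\prod_eA_e(x_{e^-},x_{e^+})$, where $\mathbf x$ runs
over all maps from the vertices of $F$ to $\V$.

\begin{lemma}\label{lem:holder}
Given three spanning trees of $F$, let $n_e$ be the number of them that omit
$e$. Then $|F(A)|\le\prod_e\|A_e\|_{3/n_e}$.
\end{lemma}

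\begin{proof}
The spaces $(\mathcal A,\|\cdot\|_r)$ form a complex interpolation scale
\cite[Section~2]{PX}. By multilinear interpolation \cite[Theorem~4.4.1]{BL},
the vectors $(1/r_e)$ for which $|F(A)|\le\prod_e\|A_e\|_{r_e}$ always holds
form a convex set. It therefore suffices to prove, for a spanning tree
$\mathcal T$, that
\begin{equation}\label{endpoint}
|F(A)|\le\prod_{e\in\mathcal T}\|A_e\|_\infty\prod_{e\notin\mathcal T}\|A_e\|_1 .
\end{equation}

Let $\Phi(x;\mathbf z)$ be a function of a vertex $x$ and a tuple of vertices
$\mathbf z$, invariant under the diagonal action of $\Gamma$. By transitivity,
$\mathcal N(\Phi)^2=\sum_{\mathbf z}|\Phi(x;\mathbf z)|^2$ does not depend on
$x$. Consider two operations that preserve invariance.

(a) Apply $A\in\mathcal A$ in the variable $x$. Averaging over $x$ shows that
$\mathcal N(A\Phi)\le\|A\|_\infty\mathcal N(\Phi)$.

(b) Form
$\sum_{\mathbf w}\Phi(x;\mathbf z,\mathbf w)\Phi'(x;\mathbf w,\mathbf z')$. By
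Cauchy--Schwarz at fixed $x$, its norm is at most
$\mathcal N(\Phi)\mathcal N(\Phi')$.

For $e\notin\mathcal T$, polar decomposition in $\mathcal A$ gives
$A_e(x,y)=\sum_{z_e}\Phi_e^-(x;z_e)\Phi_e^+(y;z_e)$ with
$\mathcal N(\Phi_e^\pm)=\|A_e\|_1^{1/2}$. Place $\Phi_e^\pm$ at the vertex
$e^\pm$. Root $\mathcal T$ and work from the leaves to the root. At each vertex,
combine the functions present by (b), summing over $z_e$ when its two
occurrences meet. (An empty product is $1$.) Pass the result to the parent by
(a), using the matrix of the tree line or its transpose. At the root no
variable $z_e$ remains, and the resulting constant function equals $F(A)$. This
proves \eqref{endpoint}.
\end{proof}

\begin{lemma}\label{lem:trees}
Let $F$ be a diagram in \eqref{diag} and $e_0$ one of its lines. There are three
spanning trees of $F$ with $n_e\ge1$ for every $e$ and $n_{e_0}\ge2$.
\end{lemma}

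\begin{proof}
Add a line $xy$ to $F$, obtaining $F^+$. We claim that every cut of $F^+$ has at
least three lines. If the cut splits the triangle or square of a block, it
contains two lines of that cycle. It contains a third, because $F^+$ stays
connected when the lines of the cycle are deleted. Suppose it splits no such
cycle but contains a pendant line $vw$. Then it separates $v=s$ from $u$ and
from $t$, so it meets a path from $v$ to $u$ through the previous block and a
path from $s$ to $t$ through the next one. Finally, if it splits no block, it
contains two links of the ring of blocks, and only one link is a single line.

Let $X$ be a nonempty set of lines of $F$, and let $F-X$ have $j$ components.
The rank of $X$ in the cographic matroid of $F$, whose independent sets are
those with connected complement, is $r(X)=|X|-j+1$. If $j\ge2$, the claim gives
$2(|X|+1)\ge3j$. In all cases, therefore, $3r(X)\ge|X|+1$.

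Edmonds' theorem \cite{Ed} states that a matroid can be partitioned into three
independent sets if $|X|\le3r(X)$ for all $X$. It applies to our matroid with a
parallel copy of $e_0$ added, and the two copies fall in different parts.
Choose a spanning tree in the complement of each part.
\end{proof}

\begin{prop}\label{prop:Pi}
If $\eta\le1$ and $p\Omega\le2$, then for all $N\ge0$ and all weights $\psi$,
\[
S(\Pi^{(N)})\le(C\eta)^{N\vee1},\qquad
S_\psi(\Pi^{(N)})\le(C\eta)^{N\vee1}\|\psi\circ\tau\|_{3/2}.
\]
\end{prop}

\begin{proof}
For $N=0$, use $|\tr(A\tilde\tau^*)|\le\|A\|_{3/2}\|\tilde\tau\|_3$ with $A=\tau$
and $A=\psi\circ\tau$. For $N\ge1$, the two lemmas and \eqref{norms} bound the
value of each diagram by $2^{5N+2}(4\eta)^N$. For the weighted bound, choose a
path from $x$ to $y$ in the diagram that uses only $\tau$-lines, and distribute
$\psi(x,y)$ along it by \eqref{split}. Take $e_0$ to be the line that carries
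$\psi$. The weighted diagram is then at most
$(5N+2)^22^{5N+1}(4\eta)^N\|\psi\circ\tau\|_{3/2}$.
\end{proof}

\section{Analysis of the lace expansion}\label{sec:boot}

\subsection{A commutator estimate}

\begin{lemma}\label{lem:comm}
Let $p<1$ and $A=\tau^{-1}$. Suppose that $\En_A(f)\le\kappa\ip f{Af}$ for all
real $f$. Then, for every weight $\psi$,
\[
\|\psi\circ\tau\|_{3/2}\le(1+4\kappa)\,S_\psi(A)\,\|\tau\|_3^2 .
\]
\end{lemma}

\begin{proof}
Put $m=S_\psi(A)$. Write $\psi(x,y)=\sum_\phi(\phi(x)-\phi(y))^2$ for a finite
family of real functions $\phi$, which we also view as diagonal matrices. Then
$\psi\circ B=\sum_\phi[\phi,[\phi,B]]$ for any $B$. Since
$[\phi,\tau]=-\tau[\phi,A]\tau$ and $[\phi,A]$ is antisymmetric,
\begin{equation}\label{double}
\psi\circ\tau=-\tau(\psi\circ A)\tau-2\sum_\phi Y_\phi^*Y_\phi,
\qquad Y_\phi=\tau^{1/2}[\phi,A]\tau .
\end{equation}
As $\|\psi\circ A\|_\infty\le m$, the first term has $3/2$-norm at most
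$m\|\tau\|_3^2$.

Define
\[
(Z_\phi f)(x)=\frac12\sum_yA(x,y)(\phi(x)-\phi(y))(f(y)-f(x)),
\qquad X_\phi=Z_\phi\tau^{1/2}.
\]
The matrix $Z_\phi$ differs from $\frac12[\phi,A]$ by a diagonal matrix. Hence
$[\phi,A]=Z_\phi-Z_\phi^*$ and $Y_\phi=\tau^{1/2}X_\phi\tau^{1/2}-X_\phi^*\tau$,
and therefore
\begin{equation}\label{YY}
\sum_\phi Y_\phi^*Y_\phi\preceq2\tau^{1/2}Q\tau^{1/2}
+2\tau\Big(\sum_\phi X_\phi X_\phi^*\Big)\tau,
\qquad Q=\sum_\phi X_\phi^*\tau X_\phi .
\end{equation}

Let $e_f(x)=\sum_y|A(x,y)|(f(x)-f(y))^2$. By Cauchy--Schwarz,
$(X_\phi f)(x)^2\le\frac14e_\phi(x)\,e_{\tau^{1/2}f}(x)$. We have
$\sum_\phi e_\phi(x)=m$ for every $x$, and
$\sum_xe_{\tau^{1/2}f}(x)\le2\kappa\ip ff$ by hypothesis. It follows that
\[
\sum_\phi\ip{X_\phi f}{X_\phi f}\le\frac{\kappa m}2\ip ff,
\qquad
\ip h{X_\phi f}^2\le\frac\kappa2\ip ff\sum_xh(x)^2e_\phi(x).
\]
Take $f=X_\phi^*h$ in the second bound, cancel, and sum over $\phi$. We obtain
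\begin{equation}\label{rowcol}
\sum_\phi X_\phi^*X_\phi\preceq\frac{\kappa m}2I,\qquad
\sum_\phi X_\phi X_\phi^*\preceq\frac{\kappa m}2I .
\end{equation}

Let $(u_i)$ and $(v_j)$ be orthonormal eigenbases of $Q$ and $\tau$. The
eigenvalues of $Q$ are obtained from those of $\tau$ by applying the nonnegative
matrix $\big(\sum_\phi\ip{v_j}{X_\phi u_i}^2\big)_{i,j}$. By \eqref{rowcol}, its
row and column sums are at most $\kappa m/2$. So
$\|Q\|_3\le\frac12\kappa m\|\tau\|_3$. By H\"older's inequality, the right side
of \eqref{YY} has $3/2$-norm at most $2\kappa m\|\tau\|_3^2$. Insert this in
\eqref{double}.
\end{proof}

\subsection{The bootstrap}

\begin{prop}\label{prop:ir}
There is an absolute $a_1>0$ such that $a(p)\le a_1$ implies \eqref{ir} and
\begin{equation}\label{crude}
|p\Omega-1+1/\chi(p)|\le C\eta,\qquad
\tfrac12G_{\chi(p)}\preceq\tau_p\preceq2G_{\chi(p)} .
\end{equation}
\end{prop}

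\begin{proof}
Note that $p<1$. Let $\Sigma=\tau^{-1}-I+J$, and let $\rho(p)$ be the maximum of
$\En_\Sigma(f)/\En_D(f)$ over nonconstant $f$. Since $\G$ is finite and
connected, $\rho$ is continuous on $[0,1)$, and $\rho(0)=0$. Write
$\mu=1-1/\chi(p)$ and $G=G_{\chi(p)}$. We show that, for small $\eta$,
\begin{equation}\label{improve}
p\Omega\le2\ \text{ and }\ \rho\le\tfrac18
\qquad\Longrightarrow\qquad
|p\Omega-\mu|\le C\eta\ \text{ and }\ \rho\le C\eta .
\end{equation}

By Proposition~\ref{prop:Pi}, the series $\Pi=\sum_N(-1)^N\Pi^{(N)}$ converges,
$S(\Pi)\le C\eta$, and $R_n\to0$ in \eqref{lace}. Thus $\tau=(I+\Pi)(I+J\tau)$,
and so
\begin{equation}\label{Sigma}
\Sigma=(I+\Pi)^{-1}-I=\sum_{n\ge1}(-\Pi)^n .
\end{equation}
The row sums of $\Sigma$ equal $p\Omega-\mu$, which gives
$|p\Omega-\mu|\le C\eta$.

The matrix $\tau^{-1}-G^{-1}=(\mu-p\Omega)D+\Sigma$ is symmetric with zero row
sums. Its quadratic form is therefore at most $(C\eta+\rho)\En_D$ in absolute
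value. Since $1-\nu\le2(1-\mu\nu)$ for $|\nu|\le1$, we have
$\En_D(f)\le2\ip f{G^{-1}f}$. Hence
\begin{equation}\label{forms}
(1-C\eta-2\rho)\,G^{-1}\preceq\tau^{-1}\preceq(1+C\eta+2\rho)\,G^{-1}.
\end{equation}
In particular $\En_{\tau^{-1}}(f)\le3\En_D(f)\le12\ip f{\tau^{-1}f}$.
Lemma~\ref{lem:comm} and \eqref{weight} now give
$\|\psi\circ\tau\|_{3/2}\le CS_\psi(D)$. By \eqref{Sigma}, \eqref{split} and
Proposition~\ref{prop:Pi},
\[
S_\psi(\Sigma)\le CS_\psi(\Pi)\le C\eta\,S_\psi(D).
\]
By \eqref{weight} this says that $\rho\le C\eta$, and \eqref{improve} is proved.

The hypotheses of \eqref{improve} hold at $0$, and its conclusions are strictly
stronger when $a_1$ is small. Since $a$ is increasing, continuity shows that the
conclusions hold on all of $[0,p]$. Now invert \eqref{forms}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tri}}

Assume first that $a(p)\le a_1$, with $a_1$ so small that $9(p\Omega)^2\le10$.
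Let $t_i$ and $g_i$ be the eigenvalues of $\tau$ and $G_{\chi(p)}$ in decreasing
order. Then $t_1=g_1=\chi(p)$, and $g_i/2\le t_i\le2g_i$ by \eqref{crude} and the
min-max principle. Recall that $b(p)=V^{-1}\sum_i\nu_i^2g_i^3$.

From $I\le\tau\le I+J\tau$ we get
$\tau^3-I=(\tau-I)(I+\tau+\tau^2)\le3J\tau^3$. Substituting the transpose of
this bound into its right side gives
\[
\nabla_p\le I+3J+9J\tau^3J .
\]
The matrix $D\tau^3D$ is positive semidefinite with constant diagonal, so its
entries are at most $\tr(D\tau^3D)$. If $t_i>4$, then $g_i>2$ and $\nu_i>1/2$,
so $t_i^3\le32\nu_i^2g_i^3$. In an eigenbasis of $\tau$, the remaining
eigenvalues contribute at most $64\tr D^2$ to $\tr(D\tau^3D)$. Thus
\[
\nabla_p(x,y)-\delta_{x,y}\le\frac C\Omega+10\frac{\chi(p)^3}V
+\frac{320}V\sum_{i\ge2}\nu_i^2g_i^3 .
\]
With \eqref{bbeta}, this proves \eqref{strong} and $a(p)\le Cb(p)$. Conversely,
if $g_i>4$, then $t_i>2$ and $g_i^3\le8t_i^3\le16(t_i-1)^2(t_i+2)$. By
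\eqref{t3}, $b(p)\le64/\Omega+16a(p)\le80a(p)$.

Now assume that $b(p)\le c_0$. We have $a(0)=1/\Omega\le c_0$. For $q\le p$, the
bound $a(q)\le a_1$ implies $a(q)\le Cb(q)\le Cc_0$, which is less than $a_1$
for small $c_0$. By continuity $a(p)\le a_1$, and the first case applies. \qed

\section{Existence of a giant}\label{sec:exist}

From now on $a(p_c)\le a_0$ with $a_0$ small, $p$ is as in \eqref{regime}, and
$V$ is large. Constants may depend on $\lambda$ unless they are called absolute.
We write $p(s)=p_c+s/\Omega$, so that $p=p(\eps)$.

\subsection{Preliminaries}

Let $q,q'\le p_c$ and $\ell=\chi(q)$. The tree-graph inequalities of \cite{AN},
the first of which is
$\P_q(x\conn y\conn z)\le\sum_w\tau_q(x,w)\tau_q(y,w)\tau_q(z,w)$, give
\begin{equation}\label{tree}
\E_q|\Cl|^2\le\ell^3,\qquad\E_q|\Cl|^3\le3\ell^5,\qquad
\E_q\ip{\one_\Cl}{\tau_{q'}\one_\Cl}\le\ell\,\nabla_{p_c}(0,0)\le2\ell .
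\end{equation}
We also use the Aizenman--Newman bounds
\begin{equation}\label{AN}
\E_q\big[|\Cl(u)||\Cl(v)|;\,u\not\conn v\big]\ge(1-a(q))\ell^2\quad(u\ne v),
\qquad(1-a(q))\Omega\ell^2\le\chi'(q)\le\Omega\ell^2 .
\end{equation}
For the first, condition on $\Cl(u)$. Deleting it lowers $\E_q|\Cl(v)|$ by at
most $\ell\sum_{z\in\Cl(u)}\tau_q(v,z)$, and the tree-graph inequality bounds
the total loss by $\ell^2\nabla_q(u,v)$. The second follows from the first,
Russo's formula and BK. Integration gives, for $q\le q'\le p_c$,
\begin{equation}\label{int}
(1-a(q'))\,\Omega(q'-q)\le\frac1{\chi(q)}-\frac1{\chi(q')}\le\Omega(q'-q).
\end{equation}

Colour each vertex green independently with probability $\gamma$, and let
$M(q,\gamma)$ be the probability that $\Cl$ contains a green vertex. By
\cite[Theorem~1.7]{I}, the triangle condition implies
$M(p(s),\gamma)\le\sqrt{12\gamma}+13s$ for $s\ge0$. Taking $\gamma=1/k$, we get
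for $k\ge1$
\begin{equation}\label{tail}
\P_{p(s)}(|\Cl|\ge k)\le C(s+k^{-1/2}),\qquad
\E_{p(s)}[|\Cl|\wedge k]\le C(sk+\sqrt k).
\end{equation}

For $A\subset\V$, let $\K_A$ be the set of clusters of percolation restricted to
$\V\setminus A$. Let $\tau_q^A$ be the corresponding two-point function,
extended by zero. Write $D(A,K)=\sum_{u\in A,v\in K}D(u,v)$ and
\[
d_q(A)=1-\frac{\ip\one{\tau_q^A\one}}{V\ell}.
\]
Thus $d_q(A)$ is the proportion of connected pairs that are disconnected by
deleting $A$. It increases with $A$.

Let $K\mapsto K^*\subset K$ be any deterministic rule. Then
\begin{equation}\label{exit}
\E_q\sum_{K\in\K_A}|K^*|\;\#\{x\notin K:x\conn K\}
\le2\ell\;\E_q\sum_{K\in\K_A}D(A,K)\,|K^*| .
\end{equation}
Indeed, each such $x$ is connected in $\V\setminus K$ to a vertex of $A$ that
has an occupied bond to $K$. The event $K\in\K_A$ depends on none of the bonds
involved, and $q\Omega\le2$.

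\subsection{Capacity}

Fix $p_*\le p_c$, to be specified after the next lemma. Write $\tau_*$, $\chi_*$
and $a_*$ for the values of $\tau$, $\chi$ and $a$ at $p_*$. For nonempty $A$,
define
\[
\cp(A)=\max_g\big(2|g|-\ip g{\tau_*g}\big)=\max_{g\ne0}\frac{|g|^2}{\ip g{\tau_*g}},
\]
where $g\ge0$ is supported on $A$ and $|g|=\sum_xg(x)$. Capacity increases with
$A$, and $1\le\cp(A)\le|A|$. The maximiser of the first expression satisfies
\begin{equation}\label{kkt}
\tau_*g\ge1\text{ on }A,\qquad\ip gg\le\ip g{\tau_*g}=|g|=\cp(A).
\end{equation}

The following lemma is the main step. It requires no regularity of $A$.

\begin{lemma}\label{lem:flux}
There are absolute constants $0<c_1\le1\le C_1$ such that the following hold for
every nonempty $A$ and every $q\le p_*$ with $\ell=\chi(q)\ge C_1$.

\smallskip\noindent
{\rm i)} $d_q(A)\ge c_1\ell\cp(A)/V$.

\smallskip\noindent
{\rm ii)} If $\ell\ge C_1(1+a_*\cp(A))^{1/2}$, then
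\[
\E_q\sum_{K\in\K_A}D(A,K)\min\{\cp(A\cup K)-\cp(A),\,\ell^2\}\ge c_1\ell\cp(A).
\]
\end{lemma}

\begin{proof}
Let $g$ be as in \eqref{kkt}, and put $h=\tau_*g$ and $J=q\Omega D$. By
\eqref{crude} and $DG_\ell D\preceq G_\ell$,
\begin{equation}\label{Jg}
\ip{Jg}{\tau_qJg}\le16\ip g{\tau_qg}\le16|g| .
\end{equation}
For $q$-percolation on all of $\G$, let $N_{xy}$ be the sum of $g(u)$ over the
directed bonds $(u,v)$ that are occupied and pivotal for the connection from $x$
to $y$. By \eqref{AN} and \eqref{crude},
\[
\sum_{x,y}\E_qN_{xy}\ge q\Omega(1-a_0)\ell^2|g|\ge\tfrac34\ell^2|g| .
\]
The pivotal bonds of a connection are linearly ordered. So BK, \eqref{kkt},
\eqref{Jg} and Cauchy--Schwarz give
\[
\sum_{x,y}\E_qN_{xy}^2\le q\Omega\,\ell^2\big(\ip gg+2\ip{Jg}{\tau_qg}\big)
\le18\ell^2|g| .
\]
Hence $\sum_{x,y}\P_q(N_{xy}>0)\ge c\ell^2|g|$. If $N_{xy}>0$, then $x$ and $y$
are connected, but not in $\V\setminus A$. This proves i).

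For ii), let $R$ be a large absolute constant. Put $K^*=\emptyset$ if
$|K|>R\ell^2$, and otherwise
\[
K^*=\{y\in K:\ h(y)\le\tfrac12,\ (\tau_*\one_K)(y)\le R\}.
\]
Call $y$ \emph{good} if $y\in K^*$ for some $K\in\K_A$, and \emph{bad} otherwise.
Note that $h\ge1$ on $A$. Suppose that $(u,v)$ contributes to $N_{xy}$, and let
$\tilde\Cl\subset\Cl(v)$ be the cluster of $v$ after this bond is deleted. Then
$\tilde\Cl$ contains $y$ and any member of $\K_A$ containing $y$, while $x$ is
connected to $u$ outside $\tilde\Cl$. Conditioning on $\tilde\Cl$ gives
\[
\sum_{x,y}\E_q[N_{xy};\,y\text{ bad}]\le\ell\sum_v(Jg)(v)\,
\E_q\sum_{y\in\Cl(v)}\Big(2h(y)+\frac{(\tau_*\one_{\Cl(v)})(y)}R
+\frac{|\Cl(v)|}{R\ell^2}\Big).
\]
By \eqref{tree}, the last two terms contribute at most $6\ell^2|g|/R$. The first
contributes
\[
2\ell\ip{Jg}{\tau_qh}\le2\ell\ip{Jg}{\tau_qJg}^{1/2}\ip g{\tau_*^3g}^{1/2}
\le8\ell|g|\,(1+a_*|g|)^{1/2}.
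\]
For large $R$ and $C_1$, the total is at most $\frac14\ell^2|g|$. By
Cauchy--Schwarz again,
$\sum_{x,y}\P_q(N_{xy}>0,\,y\text{ good})\ge c\ell^2|g|$. Then \eqref{exit} gives
\[
\E_q\sum_{K\in\K_A}D(A,K)|K^*|\ge c\ell|g| .
\]
Finally, the test function $g+(2R)^{-1}\one_{K^*}$ shows that
$\cp(A\cup K)-\cp(A)\ge|K^*|/(4R)$, and $|K^*|/(4R)\le\ell^2$.
\end{proof}

Now set $\sigma=c_1/(66C_1^2)$, and choose $p_*$ so that
$\chi_*=\sigma\chi(p_c)/8$. Call a set $A$ \emph{full} if
\[
\cp(A)\ge\frac{\chi_*^2}{2C_1^2a_*}.
\]
Summing $\nabla_{p_*}(0,y)$ over $y$ shows that $a_*\ge\chi_*^3/V$. So the
threshold is of order $V^{2/3}$, and full sets have at least $cV^{2/3}$
vertices. By \eqref{tail}, for percolation with parameter at most $p$ on $\G$ or
on any subgraph,
\begin{equation}\label{count}
\E\,\#\{\text{full clusters}\}\le C\eps V^{1/3}.
\end{equation}

\subsection{Growth of a cluster}

Give the bonds independent uniform labels in $[0,1]$. A bond is occupied at
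\emph{time} $s$ if its label is at most $p(s)$.

For nonempty $A$ and $s_0\ge0$, let $\P^{A,s_0}$ be the law under which bonds
with exactly one endpoint in $A$ have labels uniform in $(p(s_0),1]$ instead.
For $s\ge s_0$, let $A_s$ be the set of vertices connected to $A$ at time $s$.
This law describes the future of a cluster, and the labels outside it, given its
history up to a time $s_0$ at which it equals $A$.

The process $A_s$ is Markov. Each boundary bond becomes occupied at rate
$1/(\Omega(1-p(s)))$, and then attaches a cluster of unconditioned
$p(s)$-percolation on the complement of the current set. For a decreasing set
function $f$ and any $q\le p_c$, monotonicity applied to each boundary bond
bounds the generator by
\begin{equation}\label{gen}
\mathcal L_sf(A)\le\E_q\sum_{K\in\K_A}D(A,K)\,[f(A\cup K)-f(A)].
\end{equation}

\begin{prop}\label{prop:grow}
Let $0\le s_0<s_0+\delta\le\eps$.

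\smallskip\noindent
{\rm i)} $\P^{A,s_0}(A_{s_0+\delta}\text{ is not full})\le C/(\delta\sqrt{\cp(A)})$.

\smallskip\noindent
{\rm ii)} If $A$ is full, then
$\P^{A,s_0}(|A_{s_0+\delta}|\le c\delta V)\le e^{-c\delta V^{1/3}}$.
\end{prop}

\begin{proof}
i) If $A$ is not full, choose $q$ with
$\ell=\min\{\chi_*,C_1\sqrt{2\cp(A)}\}$. Then Lemma~\ref{lem:flux}~ii) applies,
and $\ell^2$ is of order $\cp(A)$. For $f=\cp^{-1/2}$, \eqref{gen} gives
$\mathcal L_sf(A)\le-c\cp(A)^{-3/2}\,\ell\cp(A)\le-c$. So $f(A_s)+cs$, stopped
when $A_s$ becomes full, is a supermartingale. Since $f\ge0$, the claim follows.

ii) By Lemma~\ref{lem:flux}~i), there is a constant $d>0$ such that
$d_{p_*}(A)\ge d$ for all full $A$. Let $L=4\chi_*^2/d$, and suppose that
$|A|\le dV/4$. At $p_*$, the expected number of pairs $(x,y)$ that are connected,
but not in $\V\setminus A$, is at least $d\chi_*V$. Pairs with $y\in A$ account
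for at most $d\chi_*V/4$. By \eqref{tree}, so do pairs in clusters larger than
$L$. Thus \eqref{exit} gives
\[
\E_{p_*}\sum_{K\in\K_A,\,|K|\le L}D(A,K)|K|\ge dV/4 .
\]
For $f(A)=e^{-|A|/L}$, it follows that $\mathcal L_sf\le-(dV/8L)f$ as long as
$|A_s|\le dV/4$. Markov's inequality gives
$\P^{A,s_0}(|A_{s_0+\delta}|\le\delta dV/16)\le e^{-\delta dV/(16L)}$.
\end{proof}

\begin{lemma}\label{lem:seed}
For fixed $\xi\in(0,1)$, there is a.a.s.\ a full cluster at time $\delta=\xi\eps$.
\end{lemma}

\begin{proof}
Fix $L\ge1$, and choose $q<p_*$ with $\ell=\chi(q)=L/\delta$. Let
$X=\sum_K|K|^2$, summed over the $q$-clusters. Then $\E X=V\ell$. By BK and
\eqref{tree}, $\Var X\le V\E_q|\Cl|^3\le3V\ell^5=o(V^2\ell^2)$. So
$X\ge V\ell/2$ a.a.s.

Let $X'$ be the contribution of those $K$ that do not lie in a full cluster at
time $\delta$. Apply Proposition~\ref{prop:grow}~i) to the cluster of the origin
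from time $0$, and use $|K|/\sqrt{\cp(K)}\le\ip{\one_K}{\tau_*\one_K}^{1/2}$.
This gives
\[
\frac{\E X'}V\le\E_q[|\Cl|\wedge\delta^{-2}]
+\frac C\delta\,\E_q\big[\ip{\one_\Cl}{\tau_*\one_\Cl}^{1/2};\,|\Cl|>\delta^{-2}\big]
\le\frac C\delta+\frac C\delta\sqrt{\ell\delta}\le\frac{C\ell}{\sqrt L},
\]
by Cauchy--Schwarz, \eqref{tree} and \eqref{tail}. If there is no full cluster,
then $X'=X$. This has probability at most $C/\sqrt L+o(1)$, and $L$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
A.a.s.\ there is a full cluster at time $\eps/2$. By \eqref{count} and
Proposition~\ref{prop:grow}~ii), the expected number of such clusters that have
not reached size $c\eps V$ at time $\eps$ is at most
$C\eps V^{1/3}e^{-c\eps V^{1/3}}\to0$.
\end{proof}

\section{Uniqueness and size of the giant}\label{sec:unique}

We now prove Theorem~\ref{thm:giant}. Take $a_0$ small compared with $\sigma$.
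By \eqref{strong}, $a(p_c)\le a_0$ if $\lambda_0$ and $\beta_0$ are small. By
\eqref{int}, replacing $\lambda$ by $\lambda_0$ changes $\eps$ by
$O(V^{-1/3})=o(\eps)$. We may therefore take $\lambda=\lambda_0$.

If $\nu_2>1/2$, then $(1-\nu_2)^{-3}\le4\beta V$. So, by \eqref{crude}, the second
eigenvalue $t_2$ of $\tau_*$ is at most $\max\{4,2(4\beta V)^{1/3}\}$. Using
this and \eqref{strong}, we choose $\beta_0$ so small that
\begin{equation}\label{choice}
t_2\le\chi_*/2,\qquad a_*\le11\chi_*^3/V .
\end{equation}

\subsection{Full clusters merge}

\begin{lemma}\label{lem:34}
If $A$ is full, then $d_{p_c}(A)\ge3/4$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flux}~i) and \eqref{choice}, $d_{p_*}(A)\ge3\sigma$. Write
$\|\tau_{p_*}^A\|_\infty=(1-t)\chi_*$, and let $f\ge0$ be a corresponding unit
eigenvector. Let $e=V^{-1/2}\one$. Since $\tau_{p_*}^A\le\tau_*$,
\[
(1-t)\chi_*\le\ip f{\tau_*f}\le\tfrac12\chi_*(1+\ip fe^2),
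\]
so $\ip fe^2\ge1-2t$. As $\tau_{p_*}^A$ is positive semidefinite,
$1-d_{p_*}(A)\ge(1-t)\ip fe^2\ge1-3t$. Hence $t\ge\sigma$.

View $p_c$-percolation as the union of $p_*$-percolation and an independent
configuration of density $(p_c-p_*)/(1-p_*)$. Cutting a path at its first bond
that is not $p_*$-occupied, we get from BK
\[
\tau_{p_c}^A\le\tau_{p_*}^A+\frac{\Omega(p_c-p_*)}{1-p_*}\,\tau_{p_*}^AD\tau_{p_c}^A .
\]
By \eqref{int}, the coefficient is at most $(1+\sigma/2)/\chi_*$ when $a_0$ is
small. Taking norms gives
$\|\tau_{p_c}^A\|_\infty\le\chi_*+(1-\sigma/2)\|\tau_{p_c}^A\|_\infty$. So
$\|\tau_{p_c}^A\|_\infty\le2\chi_*/\sigma=\chi(p_c)/4$.
\end{proof}

\begin{prop}\label{prop:merge}
Let $A$ be full and $0\le s_0<s_0+\delta\le\eps$. With $\P^{A,s_0}$-probability
at least $1-C\eps V^{1/3}e^{-c\delta V^{1/3}}$, the set $A_{s_0+\delta}$ contains
every cluster outside $A$ that is full at time $s_0$.
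\end{prop}

\begin{proof}
Write $\chi=\chi(p_c)$. We show that two disjoint full sets $A,B$, with vacant
boundaries and unconditioned labels outside $A\cup B$, become connected within
time $1/\chi$ with probability at least $c$. Supersets of full sets are full, so
this step can be repeated $\lfloor\delta\chi\rfloor$ times, conditioning each
time on the two current clusters. The proposition then follows from
\eqref{count}.

Consider an auxiliary $p_c$-percolation on all of $\G$. Call $(x,y)$
\emph{crossing} if $x\conn y$ and every occupied path between them meets both
$A$ and $B$. By Lemma~\ref{lem:34}, the expected number of crossing pairs is at
least $\chi V/2$. By \eqref{tree}, clusters larger than $4\chi^2$ account for at
most $\chi V/4$. Colour vertices green with probability $\chi^{-2}$. The expected
number of clusters whose green vertices form exactly a crossing pair is then at
least $cV/\chi^3\ge c$.

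In such a cluster, contract each member of $\K_{A\cup B}$ to a point, and take a
self-avoiding path between the two green vertices. It meets both $A$ and $B$. It
therefore contains a bond between $A$ and $B$, or passes between them through a
single $K\in\K_{A\cup B}$. The two remaining parts of the path give disjoint
connections to green vertices, which avoid $K$ in the second case. Any vertex is
connected to a green vertex with probability at most $1/\chi$. Conditioning on
$K$ and using BK, we obtain
\begin{equation}\label{bridges}
c\le\frac{2D(A,B)}{\chi^2}+\E_{p_c}\sum_{K\in\K_{A\cup B}}
\Big(1\wedge\frac{2D(A,K)}\chi\Big)\Big(1\wedge\frac{2D(B,K)}\chi\Big).
\end{equation}

Return to the process. After time $1/\chi$, it dominates the product measure in
which bonds leaving $A$ or $B$ have probability $1/(\Omega\chi)$ and bonds
outside $A\cup B$ have probability $p_c$. In this measure, let $N$ count the
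occupied bonds between $A$ and $B$, together with the $K\in\K_{A\cup B}$ that are
attached to both. By \eqref{bridges}, $\E N\ge c$. If $N\ge j$, there are $j$
bond-disjoint occupied paths from $A$ to $B$. By BK,
$\E N\le\sum_{j\ge1}\P(A\conn B)^j$, and so $\P(A\conn B)\ge c$.
\end{proof}

\subsection{Large clusters have large capacity}

\begin{lemma}\label{lem:volcap}
For every $\xi>0$ and $L\ge1$ there is $L'\ge1$ such that, for large $V$,
\[
\P_p\big(|\Cl|\ge L'\eps^{-2},\ \cp(\Cl)<L\eps^{-2}\big)\le\xi\eps .
\]
\end{lemma}

\begin{proof}
Put $k=L\eps^{-2}$ and $m=L'\eps^{-2}$. Choose $q$ with $\chi(q)=1/\eps$, so that
$\Omega(p-q)\le C\eps$ by \eqref{int}. Fix $\zeta\in(0,1)$, and let $U$ be the
union of the $q$-clusters of size at least $\zeta^2\eps^{-2}$.

Colour vertices green with probability $\eps^2$. Given that the $q$-cluster of
$0$ is $K$, its $p$-cluster contains a green vertex with probability at most
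$|K|(\eps^2+C\eps M(p,\eps^2))\le C\eps^2|K|$. A set of size at least $m$ contains
a green vertex with probability at least $1/2$. So \eqref{tail} gives
\begin{equation}\label{notU}
\P(|\Cl|\ge m,\ 0\notin U)\le C\zeta\eps,
\end{equation}
where $\Cl$ is the $p$-cluster. Hence the $p$-clusters of size at least $m$ that
have less than half their vertices in $U$ have expected total size at most
$C\zeta\eps V$.

For $1\le\ell\le\chi_*$ we have $G_{\chi_*}\preceq2G_\ell+\ell^{-2}G_{\chi_*}^3$.
To see this, treat separately the eigenvalues of $G_{\chi_*}$ below and above
$\ell$. The entries of $G_{\chi_*}^3$ are at most
$\tr G_{\chi_*}^3\le8\tr\tau_*^3\le16$. So, if $\chi(q')=\ell$, then
\eqref{crude} gives for every nonempty $A$
\[
\frac1{\cp(A)}\le\frac{\ip{\one_A}{\tau_*\one_A}}{|A|^2}
\le\frac{8\ip{\one_A}{\tau_{q'}\one_A}}{|A|^2}+\frac{32}{\ell^2}.
\]
Take $\ell=8\sqrt k$. Suppose that a $p$-cluster $K$ has $|K|\ge m$ and
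$\cp(K)<k$, and that $A=K\cap U$ has $|A|\ge|K|/2$. Then
$\ip{\one_A}{\tau_{q'}\one_A}\ge c|K|m/k$. The total size of these clusters is
therefore at most $C(k/m)\ip{\one_U}{\tau_{q'}\one_U}$.

We use BK for pairs in different $q$-clusters, and \eqref{tree} for pairs in the
same one:
\[
\E\ip{\one_U}{\tau_{q'}\one_U}\le V\ell\,\P(0\in U)^2
+V\frac{\eps^2}{\zeta^2}\,\E_q\ip{\one_\Cl}{\tau_{q'}\one_\Cl}
\le C\frac{\sqrt L}{\zeta^2}\,\eps V .
\]
The probability in the lemma is thus at most
$C(\zeta+L^{3/2}\zeta^{-2}/L')\eps$. Choose $\zeta$ small and then $L'$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:giant} i)}

The results so far show that large clusters merge after $p$ is increased a
little. The next proposition removes the need for an increase. Let $Z'_m$ be the
number of vertices outside $\Cl_1$ that lie in clusters of size at least $m$.

\begin{prop}\label{prop:absorb}
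For $\xi\in(0,1/4)$ there is $L'\ge1/\xi$ such that $m=L'\eps^{-2}$ satisfies
$\E_pZ'_m\le C\xi\eps V$ for large $V$. The constant $C$ does not depend on $\xi$.
\end{prop}

We first bound a variance. Let $Z$ be the number of vertices connected to a
green vertex, and let $M=M(p,\gamma)$. Then
\begin{equation}\label{var}
\E_p[|\Cl|;\,\Cl\text{ has no green vertex}]\le M/\gamma,\qquad
\Var Z\le5VM^3/\gamma^2 .
\end{equation}
The first bound follows from $n\gamma(1-\gamma)^n\le1-(1-\gamma)^n$, and it holds
with the same $M$ on every subgraph. Deleting a bond from a subgraph therefore
lowers $\E Z$ by at most $2pM^2/\gamma$, as one sees by conditioning on the part
that is cut off. Deleting a set $K$ lowers $\E Z$ by
$\Delta(K)\le|K|(4M^2/\gamma+\gamma)\le5|K|M^2/\gamma$. Conditioning on $\Cl$ in
$\Var Z=V\,\E[\E Z-Z;\,\Cl\text{ has no green vertex}]$ replaces $\E Z-Z$ by
$\Delta(\Cl)$. This proves the second bound.

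\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
Let $\delta=\xi\eps$ and $k=\xi^{-4}\eps^{-2}$, and take $L'$ from
Lemma~\ref{lem:volcap} with $L=\xi^{-4}$. Let $\Cl$ be the cluster of $0$ at time
$\eps$. Let $W$ be the union of the full clusters at time $2\delta$. Let
$\mathcal F$ be the event that there is a full cluster at time $\delta$ and that
$W$ lies in a single cluster at time $\eps$. By Lemma~\ref{lem:seed},
Proposition~\ref{prop:merge} and \eqref{count}, $\mathcal F$ holds a.a.s. We claim
that
\begin{equation}\label{claim}
\P(\mathcal F,\ \cp(\Cl)\ge k,\ \Cl\cap W=\emptyset)\le C\xi\eps .
\end{equation}
Give every bond an independent auxiliary label, uniform in $(p_c,1]$. Let
$\mathcal H$ be the event that some bond between $\Cl$ and $W$ has auxiliary
label at most $p(2\delta)$. We split \eqref{claim} according to $\mathcal H$.

\emph{The contribution of $\mathcal H$.} Condition on the configuration at time
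$2\delta$ and on the labels of the bonds disjoint from $W$, and suppose that
$0\notin W$. This determines the $p$-cluster of $0$ in $\V\setminus W$, and the
number $n$ of bonds joining it to $W$. Each of these bonds is occupied at time
$\eps$ independently with a probability $r\ge\eps/(2\Omega)$. Each has auxiliary
label at most $p(2\delta)$ with a probability $r'\le3\delta/\Omega$. Since
$nr'(1-r)^n\le(r'/r)(1-(1-r)^n)$,
\[
\P(\Cl\cap W=\emptyset,\ \mathcal H)\le6\xi\,\P(\Cl\cap W\ne\emptyset)\le C\xi\eps .
\]
The last step uses \eqref{tail}, as $\Cl$ is full when it meets $W$.

\emph{The contribution of $\mathcal H^c$.} Condition instead on $\Cl=A$, where
$\cp(A)\ge k$. The auxiliary labels on the boundary of $A$ and the true labels
outside $A$ have law $\P^{A,0}$. Let $A_s$ be the resulting process. By
Proposition~\ref{prop:grow}~i), $A_\delta$ is full with probability at least
$1-C\xi$. By Proposition~\ref{prop:merge}, with probability at least
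$1-C\xi-o(1)$ the set $A_{2\delta}$ contains every full cluster of time $\delta$
in $\V\setminus A$.

Suppose that this happens, that $\mathcal F$ holds, and that $A\cap W=\emptyset$.
Then such a full cluster exists and lies in $W$. Follow a path of the process at
time $2\delta$ from this cluster to $A$, up to its first vertex in $A$. All its
bonds but the last have true labels at most $p(2\delta)$, so it stays in $W$ until
its last step. The last bond has auxiliary label at most $p(2\delta)$, so
$\mathcal H$ occurs. The contribution of $\mathcal H^c$ is therefore at most
$(C\xi+o(1))\P_p(|\Cl|\ge k)\le C\xi\eps$. This proves \eqref{claim}.

On $\mathcal F$, just one $p$-cluster meets $W$. So $Z'_m$ is at most the total
size of the clusters of size at least $m$ that avoid $W$. By \eqref{claim} and
Lemma~\ref{lem:volcap}, $\E[Z'_m;\mathcal F]\le C\xi\eps V$. For $\gamma=\eps^2$,
the conditional mean of $Z$ given the bonds is at least $Z'_m/2$. Hence
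$\E(Z'_m)^2\le C\eps^2V^2$ by \eqref{var}, and
$\E[Z'_m;\mathcal F^c]=o(\eps V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:giant} i)]
Let $\xi$ and $m$ be as in Proposition~\ref{prop:absorb}, and note that
$m=o(\eps V)$. Since $|\Cl_2|\le m+Z'_m$ and $\xi$ is arbitrary,
$\E_p|\Cl_2|=o(\eps V)$. Also
\begin{equation}\label{theta}
|\theta-\P_p(|\Cl|\ge m)|\le C\xi\eps .
\end{equation}
With \eqref{tail} and Theorem~\ref{thm:exist}, this gives $\theta=\Theta(\eps)$.

Take $\gamma=\xi/m$, so that $M\le C\eps$. The difference between $Z$ and
$|\Cl_1|$ comes from other large clusters, from small clusters with a green
vertex, or from $\Cl_1$ having no green vertex. Therefore
\[
\E\big|Z-|\Cl_1|\big|\le\E_pZ'_m+\gamma V\,\E_p[|\Cl|\wedge m]+1/\gamma\le C\xi\eps V .
\]
For fixed $\xi$, \eqref{var} gives $\Var Z=O(V/\eps)=o(\eps^2V^2)$. As $\xi$ is
arbitrary, $\E_p\big||\Cl_1|-\theta V\big|=o(\eps V)$. Finally, $V\chi(p)$ is the
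expected sum of the squared cluster sizes, so
\[
\theta^2V^2\le V\chi(p)\le\E Z^2+VM/\gamma\le(\theta+C\xi\eps)^2V^2+o(\eps^2V^2).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:giant} ii)}

Assume that $\beta\to0$, and choose $q$ with $\chi(q)=1/\eps$. By \eqref{strong}
and \eqref{crude}, $a(q)\to0$ and $q\Omega\to1$. Choose $q'$ with
$1/\eps\ll\chi(q')\ll V^{1/3}$, so that also $a(q')\to0$. Applying \eqref{int} on
$[q,q']$ and on $[q',p_c]$ gives $\Omega(p_c-q)\sim\eps$. Hence $p/q-1\sim2\eps$.

Explore $\Cl$ by testing, one at a time and according to a fixed rule, untested
bonds from a discovered vertex to an undiscovered one. Let $t$ be the total
number of tests. Exactly $n=|\Cl|-1$ of them succeed. The logarithm of the
likelihood ratio of $\P_p$ to $\P_q$ for the exploration is
\[
Y=n\log\frac pq+(t-n)\log\frac{1-p}{1-q}=\alpha X-\kappa n,\qquad X=n-qt,
\]
where
\[
\kappa=-\log\frac pq-\frac{1-q}q\log\frac{1-p}{1-q}\sim2\eps^2,\qquad
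\alpha=-\frac1q\log\frac{1-p}{1-q}\sim2\eps .
\]
Wald's identities give $\E_qX=0$ and $\E_qX^2=(1-q)\E_qn\le\eps^{-1}$.
Differentiating $\E_qn$ and using \eqref{AN} gives
$\E_q[Xn]=q(1-q)\chi'(q)\sim\eps^{-2}$. By \eqref{tree}, $\E_qn^2\le\eps^{-3}$.
Therefore $\E_q(X-\eps n)^2=o(\eps^{-1})$, and
\begin{equation}\label{Y}
\E_qY=-(2+o(1))\eps,\qquad\E_qY^2=o(\eps).
\end{equation}

Fix $\xi$ and $m$ as before. Let $T\le\Omega\lceil m\rceil$ be the number of tests
until the exploration ends or has found at least $m$ vertices. Let $\Lambda_j$ be
the likelihood ratio after $j$ tests; it is a martingale under $\P_q$. Put
$r=(p-q)^2/(q(1-q))\le C\eps^2/\Omega$ and $p'=p^2/(q(1+r))\le p(C\eps)$. Then
$\E_q[\Lambda_j^2;\,T>j]=(1+r)^j\,\P_{p'}(T>j)$. By orthogonality of increments
and \eqref{tail},
\[
\E_q(\Lambda_T-1)^2=r\sum_{j\ge0}\E_q[\Lambda_j^2;\,T>j]
\le r\,e^{r\Omega\lceil m\rceil}\,\Omega\,\E_{p'}[|\Cl|\wedge\lceil m\rceil]=O(\eps).
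\]
On $\{|\Cl|<m\}$ we have $\Lambda_T=e^Y$. Since $0\le e^Y-1-Y\le Y(e^Y-1)$,
Cauchy--Schwarz and \eqref{Y} give $\E_q[e^Y-1-Y;\,|\Cl|<m]=o(\eps)$. Moreover
$\P_q(|\Cl|\ge m)\le\chi(q)/m\le\xi\eps$, and hence
$\E_q[Y;\,|\Cl|\ge m]=o(\eps)$. We conclude that
\[
\P_p(|\Cl|\ge m)=1-\E_q[e^Y;\,|\Cl|<m]=\P_q(|\Cl|\ge m)+(2+o(1))\eps .
\]
By \eqref{theta}, $|\theta-2\eps|\le C\xi\eps$ for large $V$. Since $\xi$ is
arbitrary, the proof is complete. \qed

\end{document}
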